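\documentclass[preprint,12pt]{elsarticle}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{Def}{Definition}
\newtheorem{Thm}{Theorem}
\newtheorem{Lem}{Lemma}
\newtheorem{Pro}{Proposition}
\newtheorem{Cor}{Corollary}
\newtheorem{Rmk}{Remark}
\newtheorem{Ex}{Example}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\bP}{\mathbf P}
\newcommand{\bE}{\mathbf E}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\chain}{\rightsquigarrow}

\begin{document}

\begin{frontmatter}

\title{Ollivier's Ricci curvature, harmonic coordinates and\\ the dimension of sparse graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the large scale geometry of local limits of sparse graphs with nonnegative Ollivier Ricci curvature. Every unimodular random graph with finite mean degree and nonnegative curvature carries a harmonic map to $\Z^k$, under which the distance from any given vertex agrees with a polyhedral norm up to a bounded additive error. The dimension $k$ is at most half the minimal degree. Balls have volume $(c+o(1))r^k$, the random walk converges to Brownian motion, and the scaling limit is a normed space with Lebesgue measure. In particular, this limit satisfies the curvature dimension condition $CD(0,k)$ of Lott, Sturm and Villani. A structure theorem of this kind was known for transitive graphs, by way of Gromov's theorem on polynomial growth. Our proof needs neither a group action nor a bound on the degrees.
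\end{abstract}

\end{frontmatter}

\section{Introduction}

In a tree, the neighborhoods of two adjacent vertices are as far apart as they can be. In a lattice, or in a highly clustered network, short cycles tie them together. This difference can be seen by inspecting a few vertices at a time. We ask how much it says about the shape of a large sparse graph.

In Riemannian geometry, the corresponding local condition is nonnegative Ricci curvature. It has consequences of two kinds. There are estimates, such as the Bishop-Gromov bound on the volume of balls. There is also rigidity: by the splitting theorem of Cheeger and Gromoll \cite{CG}, the universal cover of a closed manifold of nonnegative Ricci curvature is the product of some $\R^k$ and a compact space. This paper is about rigidity for graphs.

We use the curvature of Ollivier \cite{Oll}. For neighbors $x\sim y$ it is
\[
\kappa(x,y):=1-W_1(m_x,m_y),
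\]
where $m_x$ is the uniform distribution on the $d_x$ neighbors of $x$ and $W_1$ is the transportation distance. Jost and Liu \cite{JL} estimated $\kappa$ from both sides by counting triangles. They also raised the problem of relating it to curvature dimension conditions, such as that of Lott-Villani \cite{LV} and Sturm \cite{St}, and observed that such relations depend on finding the right dimension for a graph. We shall see that the curvature condition itself produces a dimension.

We say that a graph has \emph{nonnegative curvature} if
\begin{equation}\label{nn}
W_1\left(\tfrac12\delta_x+\tfrac12m_x,\ \tfrac12\delta_y+\tfrac12m_y\right)\le1\qquad\text{for all }x\sim y.
\end{equation}
This follows from $\kappa\ge0$, and it is equivalent to nonnegativity of the curvature of Lin-Lu-Yau \cite{LLY}, see \cite{BCLMP}.

A large finite graph, seen from a uniformly chosen vertex, is described in the limit by a unimodular random rooted graph \cite{BS,AL}. The definition is recalled in Section \ref{s:pre}. Such a graph need not have any symmetry. Our main result is the following.

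\begin{Thm}\label{main}
Let $(G,o)$, $G=(V,E)$, be a unimodular random graph with finite mean degree and nonnegative curvature. Then almost surely there are an integer
\[
0\le k\le\tfrac12\min_{x\in V}d_x,
\]
a norm $\|\cdot\|$ on $\R^k$ whose unit ball is a lattice polytope, and a harmonic map $F:V\to\Z^k$ with $F(o)=0$ whose image contains a lattice of rank $k$, with the following properties.
\begin{enumerate}
\item[(i)] There is a function $D:V\to[0,\infty)$ with $\max_{B(o,r)}D=o(r)$ such that for all $x,y\in V$,
\begin{equation}\label{dist}
\|F(x)-F(y)\|\le d(x,y)\le\|F(x)-F(y)\|+\min\{D(x),D(y)\}.
\end{equation}
\item[(ii)] The ratio $|B(o,r)|/r^k$ has a finite positive limit. As $r\to\infty$, the space $(V,d/r,o)$ with $r^{-k}$ times the counting measure converges, in the pointed measured Gromov-Hausdorff sense, to $(\R^k,\|\cdot\|,0)$ with a positive multiple of Lebesgue measure.
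\item[(iii)] The image under $F$ of the random walk from $o$ converges under diffusive scaling to a nondegenerate Brownian motion on $\R^k$. The graph is recurrent if and only if $k\le2$.
\end{enumerate}
\end{Thm}

Thus fractional growth exponents cannot occur, and neither can the geometry of the Heisenberg group. The bound on $k$ is attained by $\Z^k$, and every norm allowed by the theorem occurs up to isometry (Example \ref{ex}). A $k$-dimensional normed space with Lebesgue measure satisfies the condition $CD(0,k)$ of Lott, Sturm and Villani, see the concluding chapter of \cite{Vi}. So for these graphs, Ollivier's condition at scale one implies a curvature dimension condition at infinity.

We record two consequences for deterministic graphs. The first describes finite graphs near most of their vertices.

\begin{Cor}\label{finite}
Let $G_n$ be finite graphs such that the degrees of uniformly chosen vertices form a uniformly integrable sequence. Assume that the proportion of vertices on an edge violating \eqref{nn} tends to $0$. For every $\varepsilon>0$ there is $R$ such that, for large $n$, all but a proportion $\varepsilon$ of the vertices $x$ of $G_n$ have the following property. There are $r\in[1/\varepsilon,R]$ and a polyhedral normed space of dimension $k\le d_x/2$ such that for all $s\in[r,r^2]$, the ball $B(x,s)$ has Gromov-Hausdorff distance at most $\varepsilon s$ from the ball of radius $s$ in that space, and
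\[
1-\varepsilon\le\frac{|B(x,s)|}{|B(x,r)|}\Big(\frac rs\Big)^k\le1+\varepsilon .
\]
\end{Cor}

A graph is \emph{repetitive} if for every $r$ there is $R$ such that each of its rooted balls of radius $r$ has a copy within distance $R$ of every vertex. Quasi-transitive graphs are repetitive, and so are the graphs of the usual aperiodic tilings.

\begin{Cor}\label{repetitive}
A repetitive graph of nonnegative curvature has finite Gromov-Hausdorff distance from a polyhedral normed space of dimension $k\le\frac12\min_xd_x$. In particular it is quasi-isometric to $\Z^k$.
\end{Cor}

Let us compare this with earlier work. Ollivier \cite{Oll2} asked for a Bishop-Gromov theorem, and whether expanders can have nonnegative curvature. Salez \cite{Sa} ruled out sparse expanders by passing to unimodular limits, under a bound on the mean of $d_x\log d_x$. For bounded degrees, increasingly strong estimates were obtained by Hutchcroft-Lopez \cite{HL}, Brena-Hutchcroft-M\"unch \cite{BHM} and Zhou \cite{Zh}. Polynomial growth was then proved by Bai-Cheng-Hua \cite{BCH1} and Ding-Liu-Zhou \cite{DLZ}; the latter paper also reports an announcement by Brena, Hutchcroft and M\"unch. Liouville theorems are in \cite{JMR,BCH2}, and volume doubling under the Bakry-\'Emery condition is in \cite{GHH}. These estimates do not identify the geometry of the graph.

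The closest result to ours concerns transitive graphs. By Brena-Bru\`e \cite{BB} together with \cite{BHM}, a transitive graph of degree $d$ and nonnegative curvature is quasi-isometric to $\Z^k$ with $k=O(d^3)$. That proof passes to a nilpotent group through the theorems of Gromov and Trofimov, which do not apply to unimodular random graphs. Our proof of Theorem \ref{main} uses neither these theorems nor any of the growth bounds above.

We build on an idea of Hua-M\"unch \cite{HuM} and Hehl-M\"unch \cite{HeM}: a harmonic function which attains its Lipschitz constant at one vertex attains it at every vertex. In \cite{HeM} this bounds the first Betti number of a finite graph by half the minimal degree, and our bound on $k$ is the same count. We first show that a stationary Lipschitz harmonic function always attains its Lipschitz constant. The map $F$ is a maximal independent family of such functions. The main difficulty is to prove that its fibers are finite. Optimal transfer plans give a parallel transport of the edges in the coordinate directions of $F$. With it we spread a function from one fiber over the whole graph, so that it becomes almost harmonic while being flat in the coordinate directions. By maximality of $F$, it must then be almost constant. This limits the volume growth to $r^{k+1/2}$, whereas an infinite fiber would force growth $r^{k+1}$.

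Throughout, graphs are connected, locally finite and simple, and have at least two vertices. We write $d$ for the graph distance, $B(x,r)$ for closed balls, $\vol(U)=\sum_{x\in U}d_x$, and $x\simeq y$ if $d(x,y)\le1$. Weights are added in Section \ref{s:weighted}.

\section{Ollivier's Ricci curvature and unimodular random graphs}\label{s:pre}

This section fixes notation and collects the basic tools.

\subsection{Transfer plans}

We use the lazy random walk $(X_t)$ with transition probabilities
\[
p(x,\cdot)=\tfrac34\delta_x+\tfrac14m_x .
\]
Its law is $\bP_x$, its transition operator is $P$, and $\Delta=P-I$. A function is harmonic if $\Delta f=0$, which does not depend on the laziness. Note that $d_xp(x,y)$ is symmetric. Put
\[
\sigma(x):=\min_{y\sim x}p(x,y),\qquad \nabla^\pm f(x):=\max_{y\simeq x}\pm\big(f(y)-f(x)\big),
\]
and $|\nabla f|:=\max\{\nabla^+f,\nabla^-f\}$. The martingale
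\[
M^f_t:=f(X_t)-f(X_0)-\sum_{j<t}\Delta f(X_j)
\]
satisfies
\begin{equation}\label{qv}
\frac34\sum_{j<t}\bE_x\big[(\sigma|\nabla f|^2)(X_j)\big]\le\bE_x\big[(M_t^f)^2\big]\le\sum_{j<t}\bE_x\big[|\nabla f|^2(X_j)\big].
\end{equation}
The lower bound holds since the variance of $f$ under $p(x,\cdot)$ is at least $p(x,x)p(x,y)(f(y)-f(x))^2$ for every $y$.

From now on $G$ has nonnegative curvature. Transfer plans of the following kind appear in \cite{Mu,MS,Zh,BCH2}.

\begin{Lem}\label{plan}
For $x\ne y$ there is a coupling $(X',Y')$ of $p(x,\cdot)$ and $p(y,\cdot)$ such that
\begin{itemize}
\item the mean of $d(X',Y')$ is at most $d(x,y)$;
\item $(X',Y')=(x,y)$ with probability at least $\frac14$;
\item $d(X',Y')=d(x,y)-1$ with probability at least $\frac12(\sigma(x)+\sigma(y))$.
\end{itemize}
\end{Lem}

\begin{proof}
By \eqref{nn} and the triangle inequality for $W_1$, there is a coupling of cost at most $d(x,y)$ with mass at least $\frac12$ at $(x,y)$. Let $x^+$ be a neighbor of $x$ closer to $y$. For every $y'\ne y$, move all the mass at $(x^+,y')$ to $(x^+,y)$, and the same amount from $(x,y)$ to $(x,y')$. The marginals are unchanged. The cost changes by $-1+d(x,y')-d(x^+,y')\le0$ per unit of mass. Now $(x^+,y)$ has mass $p(x,x^+)\ge\sigma(x)$, and $(x,y)$ has lost at most $\frac14$. Average this plan with the one obtained by exchanging the roles of $x$ and $y$.
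\end{proof}

For $x=y$ we always use the diagonal coupling. By the lemma, $P$ preserves the class of $1$-Lipschitz functions. For such a function $f$, the martingale $P^{t-j}f(X_j)$, $0\le j\le t$, has conditional variances at most $1$. Hence (cf.\ \cite{Oll,BHM})
\begin{equation}\label{var}
\operatorname{Var}_x f(X_t)\le t.
\end{equation}
Given a root $o$, we put
\[
g:=d(o,\cdot),\qquad\varphi(t):=P^tg(o),\qquad\rho(T):=\max_{t\le T}\varphi(t).
\]
Since $P^tg$ is $1$-Lipschitz,
\begin{equation}\label{phi}
P^tg\le g+\varphi(t),\qquad|\varphi(s+t)-\varphi(t)|\le\varphi(s).
\end{equation}

\subsection{Unimodular and stationary laws}

We refer to \cite{AL,BC} for the following background. Isomorphism classes of rooted graphs form a Polish space under local convergence. So do those of \emph{marked} graphs $(G,o,F)$, where $F:V\to\R^k$ is given up to an additive constant, that is, by its increments along oriented edges. We normalize $F(o)=0$. Adding uniformly Lipschitz marks to a tight family of laws gives a tight family.

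\begin{Def}
A law $\PP_0$ of rooted, possibly marked, graphs is unimodular if it satisfies the mass transport principle
\[
\EE_0\sum_{x}\theta(G,o,x)=\EE_0\sum_x\theta(G,x,o)
\]
for all measurable $\theta\ge0$. A law is stationary if it is preserved by moving the root from $o$ to $X_1$. It is ergodic if all events that do not depend on the position of the root are trivial.
\end{Def}

Unimodular laws and stationary laws are mixtures of ergodic ones of the same kind. Ergodic stationary laws are extremal among stationary laws, and Birkhoff's theorem applies to them along the walk. Under a stationary law, a property that holds almost surely at the root holds almost surely at every vertex. Finally, $P$ preserves bounded continuous functions of the rooted marked graph.

Theorem \ref{main} is trivial for finite graphs, with $k=0$. We may therefore \emph{fix an ergodic unimodular law $\PP_0$ of infinite graphs of nonnegative curvature with $\EE_0d_o<\infty$}. Let $\PP$ be $\PP_0$ biased by $d_o$. It has the same null sets, it is stationary and ergodic, and it is reversible: $(G,X_0,X_1)$ and $(G,X_1,X_0)$ have the same law.

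\section{Ollivier's Ricci curvature and the random walk}

We need two facts about the walk. It is diffusive along a sequence of times, and its statistics up to time $T$ do not change if the starting point is moved by $O(\sqrt T)$. Some care is required because $\sigma$ is not bounded below.

\subsection{Displacement}

We combine a variant of the total variation estimate of \cite{Mu,Sa} with a symmetrization familiar from speed estimates on groups \cite{EK}.

\begin{Lem}\label{disp}
Almost surely, all bounded harmonic functions on $G$ are constant, and $\liminf_{T\to\infty}\rho(T)/\sqrt T<\infty$.
\end{Lem}

\begin{proof}
Let $0<\lambda\le1$. Before each step, stop the walker at its current position $x$ with probability $\lambda\sigma(x)/(1+\lambda\sigma(x))$. The number $\tau$ of steps made is finite by the ergodic theorem. Let $Q(x,\cdot)$ be the law of $X_\tau$ under $\bP_x$. Reversing paths shows that $d_x\sigma(x)Q(x,z)$ is symmetric.

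Put $\alpha=\sqrt{8\lambda}$. We have $e^s\ge1+s$ for all $s$, and $e^\alpha\ge1+\alpha+\alpha^2/2$. So for the coupling of Lemma \ref{plan}, the mean of $e^{-\alpha(d(X',Y')-d(x,y))}$ is at least
\[
1+2\lambda(\sigma(x)+\sigma(y))\ge(1+\lambda\sigma(x))(1+\lambda\sigma(y)).
\]
Run two walkers with these couplings. Stop them independently until they meet, and together afterwards. Up to the meeting time, $e^{-\alpha d(X_j,Y_j)}$ times the indicator that neither has been stopped is a bounded submartingale. So they meet with probability at least $e^{-\alpha d(x,y)}$, and
\begin{equation}\label{tv}
\frac12\sum_z|Q(x,z)-Q(y,z)|\le\sqrt{8\lambda}\,d(x,y).
\end{equation}
A bounded harmonic function $h$ satisfies $Qh=h$. Letting $\lambda\to0$ shows that it is constant.

Under $\bP_o$, the expected number of steps made from $z$ is $Q(o,z)/(\lambda\sigma(z))$. By symmetry and mass transport, $\EE[\sigma(o)\tau]=1/\lambda$. In particular optional stopping applies to $M^g$, and the same computation gives
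\begin{align*}
\lambda\,\EE[\sigma(o)d(o,X_\tau)]&=\EE\sum_z\frac{d_z}{d_o}Q(z,o)\,\big(\Delta d(o,\cdot)\big)(z)\\
&=\EE\sum_xQ(X_0,x)\big(d(x,X_1)-d(x,X_0)\big)\\
&=\frac12\EE\sum_x\big(Q(X_0,x)-Q(X_1,x)\big)\big(d(x,X_1)-d(x,X_0)\big).
\end{align*}
The last step is reversibility. By \eqref{tv} this is at most $\sqrt{8\lambda}$. Hence the variables $\sqrt\lambda\,d(o,X_\tau)$ are tight under $\PP$. By stationarity and the Markov property at time $t$,
\[
\PP\big(d(o,X_t)>2r\big)\le\lambda t+2\PP\big(d(o,X_\tau)>r\big).
\]
Taking $\lambda t$ small, we see that the variables $d(o,X_t)/\sqrt t$ are tight. By \eqref{var}, so are the variables $\varphi(t)/\sqrt t$.

Given $\eta>0$, choose $A$ with $\PP(\varphi(t)>A\sqrt t)\le\eta$ for all $t$. With probability at least $1-4\eta$, fewer than $T/2$ times $t\in[1,2T]$ satisfy $\varphi(t)>A\sqrt t$. Then for every $t\le T$ there is $s\in[1,T]$ such that neither $s$ nor $s+t$ is among these times, and \eqref{phi} gives $\varphi(t)\le\varphi(s)+\varphi(s+t)\le3A\sqrt T$. So with probability at least $1-4\eta$ we have $\rho(T)\le3A\sqrt T$ for infinitely many $T$.
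\end{proof}

\subsection{Change of the starting point}

The next proof uses coupling by change of measure. This goes back to \cite{ATW} and was applied to graphs of bounded degree in \cite{Zh,BCH2}.

\begin{Lem}\label{start}
Let $\mu$ be an ergodic stationary law of marked graphs of nonnegative curvature. For $\mu$-almost every $(G,o,F)$, the following holds for all sequences $T_n\to\infty$ and $x_n,y_n\in V$ with $d(o,x_n),d(o,y_n)=O(\sqrt{T_n})$.
\begin{enumerate}
\item[(a)] For every bounded continuous $\theta$, the averages $T_n^{-1}\sum_{j<T_n}\theta(G,X_j,F)$ converge to $\int\theta\,d\mu$ in $\bP_{x_n}$-probability.
\item[(b)] If $U_n\subset V$ and $\bP_{y_n}(X_{T_n}\in U_n)\to0$, then $\bP_{x_n}(X_{T_n}\in U_n)\to0$.
\end{enumerate}
\end{Lem}

\begin{proof}
Fix $(G,o,F)$ such that the empirical measures of $(G,X_j,F)$ converge weakly to $\mu$, $\bP_o$-almost surely. Let $\bar\sigma>0$ be the mean of $\sigma(o)$. We drop the index $n$. Let $d(x,y)\le A\sqrt T$, fix $\delta\in(0,1]$, and put $s=\lceil\delta T\rceil$. We claim:

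\emph{Suppose that $s^{-1}\sum_{j<s}\sigma(X_j)\to\bar\sigma$ in $\bP_y$-probability. If the events $\mathcal A=\mathcal A_n$ depend only on $(X_j)_{s\le j\le T}$ and $\bP_y(\mathcal A)\to0$, then $\bP_x(\mathcal A)\to0$.}

Fix $H>0$ and put $\gamma=H/\sqrt T$, which is eventually at most $1$. For each pair $z\ne z'$, modify the plan of Lemma \ref{plan} by moving the mass $\gamma\sigma(z')$ from $(z,z')$ to $(z,z'')$, where $z''$ is a neighbor of $z'$ closer to $z$. Let $(X_j,Y_j)$ be the resulting chain started at $(x,y)$, and let $\zeta$ be the meeting time. Then $X$ has law $\bP_x$. Given the joint past, a step of $Y$ from $z'$ has $\chi^2$-divergence at most
\[
\gamma^2\sigma(z')^2\Big(\frac1{\sigma(z')}+\frac43\Big)\le\gamma^2
\]
from $p(z',\cdot)$. By the chain rule and convexity, the law of $(Y_j)_{j\le T}$ has relative entropy at most $H^2$ with respect to $\bP_y$. So an event of $\bP_y$-probability $\varepsilon$ has probability at most $(H^2+\log2)/\log(1/\varepsilon)$ for $Y$. In particular, with probability tending to $1$, we have $Y\notin\mathcal A$ and $\sum_{j<s}\sigma(Y_j)\ge\bar\sigma s/2$.

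On the other hand, $d(X_t,Y_t)+\gamma\sum_{j<\min(t,\zeta)}\sigma(Y_j)$ is a nonnegative supermartingale. By Markov's inequality, $\zeta>s$ has probability at most $2A/(H\delta\bar\sigma)+o(1)$. The same bound then holds for $\bP_x(\mathcal A)$. Letting $H\to\infty$ proves the claim.

Apply the claim with $y=o$ to the event that $|\sum_{s\le j<T}(\theta(G,X_j,F)-\int\theta\,d\mu)|>\delta T$. Since $\delta$ is arbitrary, this gives (a). By (a), the hypothesis of the claim holds for $y_n$ with $\delta=1$. This gives (b).
\end{proof}

\section{Harmonic coordinates}\label{s:coord}

In this section we construct the map $F$ and prove that its fibers are finite.

\subsection{The polytope of increments}

\begin{Pro}\label{sharp}
Consider an ergodic stationary law of $(G,o,f)$, where $(G,o)$ has law $\PP$ and $f:V\to\R$ is harmonic and $1$-Lipschitz. There is a constant $a$ such that almost surely $\nabla^+f(x)=a$ for all $x\in V$.
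\end{Pro}

\begin{proof}
The number
\[
a:=\limsup_{d(x,y)\to\infty}\frac{f(y)-f(x)}{d(x,y)}\qquad(x\text{ fixed})
\]
does not depend on $x$, so it is almost surely constant. By the maximum principle $a\in[0,1]$. Put $q:=\max\{0,\,a-\nabla^+f,\,\nabla^-f-a\}$. It suffices to prove $\EE[(\sigma q^2)(o)]=0$. Indeed, then $\nabla^-f\le a$ everywhere, so that $f$ is $a$-Lipschitz, and also $\nabla^+f\ge a$ everywhere.

We compare $f$ with its sup-convolution, a standard device for viscosity solutions \cite{CIL}. For $L\ge1$ let
\[
\Phi(x):=\max_y\Big(f(y)-\frac{d(x,y)^2}{2L}\Big),\qquad h:=\Phi-f\ge0 .
\]
Let $r(x)$ be the distance from $x$ to a maximizer $y$. Then $r(x)\le2L$. Using the same $y$ at the neighbors of $x$ gives
\[
\nabla^+\Phi\ge\frac rL-\frac1{2L},\qquad\nabla^-\Phi\le\frac rL+\frac1{2L}.
\]
Hence $h$ is $4$-Lipschitz, and
\begin{equation}\label{q}
q\le|\nabla h|+\Big|\frac rL-a\Big|+\frac1{2L}.
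\end{equation}
For the coupling of Lemma \ref{plan} we have $\Phi(X')\ge f(Y')-d(X',Y')^2/(2L)$. The distance changes by at most $2$ and does not increase in the mean, so the mean of $d(X',Y')^2$ is at most $d(x,y)^2+4$. Therefore
\begin{equation}\label{dh}
\Delta h=\Delta\Phi\ge-2/L.
\end{equation}
The functions
\[
b_L(x):=\sup_y\frac{\big(f(y)-f(x)-a\,d(x,y)\big)_+}{L+d(x,y)}\le1
\]
decrease pointwise to $0$ as $L\to\infty$. Since $h\le ar+3Lb_L-r^2/(2L)$,
\begin{equation}\label{hup}
\frac hL\le\frac{a^2}2-\frac12\Big(\frac rL-a\Big)^2+3b_L .
\end{equation}

Fix a typical realization. By the definition of $a$ there is a sequence $L\to\infty$ along which $h(o)/L\ge a^2/2-o(1)$. For $a>0$ take $L=d(o,y)/a$ with suitable $y$, and for $a=0$ take any sequence. Fix $\eta\in(0,1)$ and put $t=\lceil\eta^2L^2\rceil$. The ergodic theorem and the monotonicity in $L$ give
\begin{equation}\label{bl}
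\frac1t\sum_{j\le2t}\bE_ob_L(X_j)\to0 .
\end{equation}
By \eqref{dh}, $\bE_oh(X_j)\ge h(o)-2j/L$. Together with \eqref{hup} and \eqref{bl} this yields
\begin{equation}\label{ra}
\frac1t\sum_{j<t}\bE_o\Big(\frac{r(X_j)}L-a\Big)^2\le4\eta^2+o(1).
\end{equation}

Next, use \eqref{bl} to choose $s\in[t,2t]$ with $\bE_ob_L(X_s)\to0$. By \eqref{dh} and \eqref{hup},
\[
M^h_s\le3Lb_L(X_s)+2s/L+o(L).
\]
As $M_s^h$ has mean zero, $\bE_o|M^h_s|=2\bE_o(M_s^h)_+\le(8\eta+o(1))\sqrt t$. The increments of $M^h$ are bounded by $8$, so $\bE_o(M_s^h)^4\le Ct^2$. Here and in the rest of the proof, $C$ denotes absolute constants. H\"older's inequality gives, for large $L$,
\[
\bE_o(M^h_s)^2\le\big(\bE_o|M^h_s|\big)^{2/3}\big(\bE_o(M^h_s)^4\big)^{1/3}\le C\eta^{2/3}t .
\]
Combining this with \eqref{qv}, \eqref{q} and \eqref{ra}, we obtain
\[
\EE[(\sigma q^2)(o)]=\lim\frac1t\sum_{j<t}\bE_o\big[(\sigma q^2)(X_j)\big]\le C\eta^{2/3}.
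\]
Now let $\eta\to0$.
\end{proof}

\begin{Def}
A frame of rank $k\ge0$ over $\PP$ is a stationary law of $(G,o,F)$ such that $(G,o)$ has law $\PP$, the map $F:V\to\R^k$ is harmonic and Lipschitz with a deterministic constant, and its increments span $\R^k$.
\end{Def}

There is a frame of rank $0$. Since $\PP$ is extremal, almost every ergodic component of a frame is a frame. For an ergodic frame, apply Proposition \ref{sharp} to multiples of $\xi\cdot F$ for all $\xi\in\Q^k$. A compact convex set is determined by its support function. So there is a deterministic polytope $K$ such that almost surely
\begin{equation}\label{K}
\operatorname{conv}\{F(y)-F(x):y\simeq x\}=K\qquad\text{for every }x\in V.
\end{equation}
In particular, \emph{each vertex of $K$ is the increment of $F$ along some edge out of each $x\in V$}. Reversing edges shows $K=-K$. As $K$ spans $\R^k$, it is the unit ball of a norm $\|\cdot\|$, and it has at least $2k$ nonzero vertices. Thus
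\begin{equation}\label{lower}
2k\le\min_xd_x,\qquad\|F(x)-F(y)\|\le d(x,y).
\end{equation}

In particular the rank is bounded. \emph{We fix an ergodic frame of maximal rank $k$.} Choose $k$ vertices of $K$ whose determinant is largest in absolute value, and change coordinates so that they become the standard basis $e_1,\dots,e_k$. By Cramer's rule $K\subset[-1,1]^k$, so each coordinate of $F$ is $1$-Lipschitz. We write $|\cdot|_1$, $|\cdot|$ and $|\cdot|_\infty$ for the $\ell^1$, Euclidean and maximum norms.

\begin{Lem}\label{max}
Consider a stationary law of $(G,o,F,\Psi)$ such that $(G,o,F)$ is our frame and $\Psi:V\to\R$ is harmonic and Lipschitz with a deterministic constant. Then almost surely $\Psi=\xi\cdot F+\mathrm{const}$ for some $\xi\in\R^k$.
\end{Lem}

\begin{proof}
The contrary event does not depend on the root. If it has positive probability, conditioning on it gives a stationary law. The marginal of $(G,o)$ is stationary and bounded by a multiple of $\PP$, so it equals $\PP$. Then $(F,\Psi)$ defines a frame of rank $k+1$, which is impossible.
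\end{proof}

The process $F(X_t)$ is a martingale with bounded increments. Its mean covariance per step,
\[
\Sigma:=\EE\sum_yp(o,y)F(y)F(y)^{\top},
\]
is positive definite by \eqref{K}. The ergodic theorem and the martingale central limit theorem \cite{HH} show that, almost surely, $F(X_{\lfloor nt\rfloor})/\sqrt n$ converges under $\bP_o$ to Brownian motion with covariance $\Sigma$. Using Lemma \ref{start}(a) instead, we get
\begin{equation}\label{clt}
\frac{F(X_t)-F(x)}{\sqrt t}\Longrightarrow\mathcal N(0,\Sigma)\quad\text{under }\bP_x,\text{ uniformly in }x\in B(o,\sqrt t).
\end{equation}

\subsection{Parallel transport}\label{s:transport}

This subsection is deterministic. It uses only nonnegative curvature, harmonicity of $F$, and \eqref{K} in the coordinates just chosen.

We call $x$ and $y$ \emph{$j$-aligned} if they are joined by a path, possibly of length $0$, along which the increments of $F$ all equal $e_j$ or all equal $-e_j$. We write $x\chain y$ if there are vertices $x=z_0,z_1,\dots,z_k=y$ such that $z_{j-1}$ and $z_j$ are $j$-aligned for each $j$. Clearly $x\chain x$, and
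\begin{equation}\label{chain}
x\chain y\quad\Longrightarrow\quad d(x,y)\le|F(x)-F(y)|_1 .
\end{equation}

\begin{Lem}\label{transport}
Let $x\chain y$.
\begin{enumerate}
\item[(a)] There is a coupling of $p(x,\cdot)$ and $p(y,\cdot)$ with $X'\chain Y'$ almost surely. In particular, for each $x'\simeq x$ there is $y'\simeq y$ with $x'\chain y'$, and for each $y'\simeq y$ there is such an $x'\simeq x$.
\item[(b)] For each $j$ and each sign, there is $x'\sim x$ with $x'\chain y$ and
\[
F(x')-F(x)\in\pm e_j+\Z e_1+\dots+\Z e_{j-1}.
\]
\item[(c)] For each $j$ and each sign, there is $y'\sim y$ with $x\chain y'$ and
\[
F(y')-F(y)\in\pm e_j+\Z e_{j+1}+\dots+\Z e_k.
\]
\end{enumerate}
\end{Lem}

\begin{proof}
Since $e_j$ is a vertex of $K$, there is $\xi$ with $\xi\cdot e_j=1$ and $\xi\cdot w<1$ for all other $w\in K$. The quantity
\[
d(z,z')-\xi\cdot\big(F(z')-F(z)\big)
\]
is nonnegative. It vanishes exactly when some path from $z$ to $z'$ has all increments equal to $e_j$. As $F$ is harmonic, its mean does not increase under the coupling of Lemma \ref{plan}. So this coupling takes a $j$-aligned pair to $j$-aligned pairs almost surely. Gluing the couplings along $z_0,\dots,z_k$ proves (a).

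For each sign there is a neighbor $z'_{j-1}$ of $z_{j-1}$, with increment $\pm e_j$, which is $j$-aligned with $z_j$. If the path from $z_{j-1}$ to $z_j$ starts with that increment, take its next vertex. Otherwise any neighbor with that increment will do, as it prolongs the path. By the first paragraph, we can then choose $z'_i\simeq z_i$ for $i=j-2,\dots,0$ so that $z'_i$ and $z'_{i+1}$ are $(i+1)$-aligned. The sequence $z'_0,\dots,z'_{j-1},z_j,\dots,z_k$ shows that $x'=z_0'$ satisfies (b). The proof of (c) is the same, read from the other end.
\end{proof}

As a first application, the fibers of $F$ are coarsely connected.

\begin{Lem}\label{connected}
There is a constant $C_k$ such that any $x,y$ with $|F(x)-F(y)|_\infty\le1$ are joined by a path on which $|F-F(x)|_\infty\le C_k$.
\end{Lem}

\begin{proof}
Take any path $x=y_0,\dots,y_n=y$. Starting from $x_0=x$, we construct $x_i$ with $x_i\chain y_i$ and $|F(x_i)-F(x)|_\infty\le1$. Given $x_i$, Lemma \ref{transport}(a) provides $x'\simeq x_i$ with $x'\chain y_{i+1}$. We correct the coordinates of $F(x')$ in the order $k,k-1,\dots,1$, using the moves of Lemma \ref{transport}(b). A move for the coordinate $j$ preserves the higher coordinates and changes the lower ones by at most $1$. So at most $1+2+\dots+2^{k-1}$ moves lead to a suitable $x_{i+1}$, and $d(x_i,x_{i+1})\le2^k$. Finally $d(x_n,y)\le2k$ by \eqref{chain}. Join $x_0,\dots,x_n,y$ by geodesics.
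\end{proof}

\subsection{Finiteness of the fibers}

The following estimate is the central step. Its constants do not depend on $A$. It says that after time $2T$, the distance of the walk from $o$ is controlled by the coordinates of its starting point.

\begin{Pro}\label{key}
Almost surely, for every $A$ there is $T_0$ with the following property. If $T\ge T_0$ and $\rho(T)\le A\sqrt T$, then
\begin{equation}\label{keyeq}
P^{2T}g(x)\le|F(x)|_1+3\rho(T)+(3k+1)\sqrt T\qquad\text{for all }x\in B(o,A\sqrt T).
\end{equation}
\end{Pro}

\begin{proof}
Fix a realization for which \eqref{K} and Lemma \ref{start} hold. Consider any sequence of pairs $(T,x)$ with $T\to\infty$, $\rho(T)\le A\sqrt T$ and $x\in B(o,A\sqrt T)$. We show that \eqref{keyeq} holds eventually. Put $L=\sqrt T$ and
\[
u:=\frac1T\sum_{j<T}P^jg .
\]
Then $u$ is nonnegative and $1$-Lipschitz, and $u(o)\le\rho(T)$. By \eqref{phi},
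\begin{equation}\label{u}
\Delta u=\frac{P^Tg-g}T\le\frac{\rho(T)}T,\qquad P^{2T}g\le P^Tu+\rho(T).
\end{equation}
For the second inequality, apply $P^{T+j}$ to $P^{T-j}g\le g+\rho(T)$ and average over $j<T$. Now define
\[
\tilde u(z):=u(z)+\frac{|F(z)-F(x)|^2}L,\qquad\Psi(z):=\min\{\tilde u(z'):z\chain z'\}\ge0 .
\]
By \eqref{chain} the minimum is attained, say at $z^*$.

\smallskip
\emph{Step 1: properties of $\Psi$.} By \eqref{chain} and the inequality $|b|_1\le|b|^2/L+kL/4$ for $b\in\R^k$,
\begin{equation}\label{sandwich}
u-|F-F(x)|_1-\frac{kL}4\le\Psi\le\tilde u .
\end{equation}
Since $F$ is harmonic, $\Delta|F-F(x)|^2\le k$. So Lemma \ref{transport}(a) gives
\begin{equation}\label{super}
\Delta\Psi(z)\le\Delta\tilde u(z^*)\le\beta:=\frac{\rho(T)}T+\frac kL=O(1/L).
\end{equation}
By Lemma \ref{transport}(b), for every $z$, every $j$ and each sign there is $z'\sim z$ with
\begin{equation}\label{flat}
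\Psi(z')\le\Psi(z),\qquad F(z')-F(z)\in\pm e_j+\Z e_1+\dots+\Z e_{j-1}.
\end{equation}

We also claim that $\Psi$ is Lipschitz with a constant depending only on $k$. For $k=0$ we have $\Psi=u$, so let $k\ge1$. Lemma \ref{transport}(c) supplies $2k$ increments $w\in\{-1,0,1\}^k$ at $z^*$. Every $b\ne0$ has negative scalar product with one of them, as we see from the last nonzero coordinate of $b$. There are finitely many such systems of increments. By compactness of the sphere, $\min_wb\cdot w\le-c_k|b|$ for some $c_k>0$. Take $b=F(z^*)-F(x)$. Minimality of $z^*$ gives
\[
0\le1+\frac{k-2c_k|b|}L .
\]
So $|b|/L$, and hence $|\nabla\tilde u|(z^*)$, is bounded in terms of $k$. By Lemma \ref{transport}(a), $\nabla^+\Psi(z)\le|\nabla\tilde u|(z^*)$. This proves the claim.

\smallskip
\emph{Step 2: the gradient of $\Psi$ is small along the walk.} Following edges with increments $\pm e_j$ from $o$, we find $y$ with
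\[
|F(y)-F(x)|_\infty\le1,\qquad d(o,y)\le|F(x)|_1\le kAL .
\]
Then
\begin{equation}\label{psiy}
\Psi(y)\le\tilde u(y)\le|F(x)|_1+\rho(T)+k/L=O(L).
\end{equation}
Let $\nu_T$ be the law of $(G,X_J,F,\Psi)$, where the walk starts at $y$ and $J$ is independent and uniform in $\{0,\dots,T-1\}$. By Lemma \ref{start}(a), the law of $(G,X_J,F)$ converges weakly to our frame. By Step 1, the laws $\nu_T$ are therefore tight. Let $\nu$ be a subsequential limit. One step of the walk changes $\nu_T$ by at most $1/T$ in total variation, so $\nu$ is stationary. Furthermore $\beta-\Delta\Psi\ge0$, and
\[
\sum_{j<T}\bE_y(\beta-\Delta\Psi)(X_j)=\beta T+\Psi(y)-\bE_y\Psi(X_T)\le\beta T+\Psi(y)=O(L).
\]
So the $\nu_T$-mean of $|\Delta\Psi|$ at the root is $O(1/L)$. Hence $\Psi$ is harmonic $\nu$-almost surely, and by Lemma \ref{max} it has the form $\xi\cdot F+\mathrm{const}$.

Condition \eqref{flat} at the root is closed, so it holds $\nu$-almost surely. For $j=1$ it gives $\pm\xi_1\le0$. For $j=2$ it then gives $\pm\xi_2\le0$, and so on. Thus $\xi=0$. This is true for every subsequential limit, and so by \eqref{qv}
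\begin{equation}\label{small}
\bE_y(M_T^\Psi)^2\le\sum_{j<T}\bE_y|\nabla\Psi|^2(X_j)=o(T).
\end{equation}

\smallskip
\emph{Step 3: passing from $y$ to $x$.} By \eqref{super},
\begin{equation}\label{doob}
0\le\Psi(X_T)\le\Psi(X_0)+\beta T+M_T^\Psi .
\end{equation}
Fix $\varepsilon>0$. By \eqref{small}, the event $\Psi(X_T)>\Psi(y)+\beta T+\varepsilon L$ has $\bP_y$-probability tending to $0$. By Lemma \ref{start}(b), its $\bP_x$-probability also tends to $0$. Moreover $\Psi(x)\le u(x)=O(L)$. So \eqref{doob} and \eqref{qv} show that $\Psi(X_T)/L$ has bounded second moment under $\bP_x$. It follows that
\[
P^T\Psi(x)\le\Psi(y)+\beta T+o(L)\le|F(x)|_1+2\rho(T)+kL+o(L).
\]
Since $\bE_x|F(X_T)-F(x)|_1\le kL$, inequality \eqref{sandwich} gives
\[
P^Tu(x)\le|F(x)|_1+2\rho(T)+3kL+o(L).
\]
Together with \eqref{u}, this proves \eqref{keyeq} for large $T$.
\end{proof}

\begin{Pro}\label{fibers}
Almost surely, all the sets $V_z:=F^{-1}\big(z+[0,1)^k\big)$, $z\in\Z^k$, are finite.
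\end{Pro}

\begin{proof}
\emph{Step 1: the walk is diffusive at all times.} By Lemma \ref{disp} there is $A\ge4k+2$ with $\rho(T)\le A\sqrt T$ for arbitrarily large $T$. Take such a $T$, and let $t\le34T$. By \eqref{phi} and \eqref{var}, $\bE_og(X_t)^2\le A'T$, where $A'=(34A)^2+34$. Hence
\[
\bE_o\big[g(X_t);\,g(X_t)>A'\sqrt T\big]\le\sqrt T .
\]
We bound $P^{2T}g$ by \eqref{keyeq} on $B(o,A'\sqrt T)$, and by $g+2\rho(T)$ elsewhere. If $T\ge T_0(A')$, this gives
\[
\varphi(t+2T)\le\bE_o|F(X_t)|_1+3\rho(T)+(3k+2)\sqrt T\le(3A+9k+2)\sqrt T\le6A\sqrt T .
\]
Also $\rho(2T)\le2A\sqrt T$. Thus $\rho(36T)\le A\sqrt{36T}$, and we can iterate. As $\rho$ is monotone, after enlarging $A$ we have $\rho(T)\le A\sqrt T$ for all $T$.

\smallskip
\emph{Step 2: an upper bound for the volume.} Fix an integer $N\ge1$, and put $t=N^2T$ with $T$ large. Let $x\in B(o,N\sqrt T)$. Then $|F(x)|_\infty\le\sqrt t$, so \eqref{clt} gives
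\[
\bP_x\big(|F(X_t)|_1\le\sqrt T\big)\ge2cN^{-k},
\]
with $c>0$ independent of $N$. Also $\bE_xg(X_t)\le(A+1)N\sqrt T$. By Markov's inequality there is $A''$, depending on $N$ but not on $T$, such that with probability at least $cN^{-k}$ both $|F(X_t)|_1\le\sqrt T$ and $g(X_t)\le A''\sqrt T$. On this event, for large $T$, Proposition \ref{key} gives
\[
P^{2T}g(X_t)\le\tfrac12C\sqrt T,\qquad C:=\lceil6A+6k+4\rceil .
\]
Another use of Markov's inequality shows that
\[
\bP_x\big(X_{t+2T}\in B(o,C\sqrt T)\big)\ge\tfrac12cN^{-k}.
\]
We multiply by $d_x$ and sum over $x$. Since $\vol$ is an invariant measure,
\[
\vol B(o,N\sqrt T)\le2c^{-1}N^k\,\vol B(o,C\sqrt T)\qquad\text{for all large }T.
\]
Choose an integer $b\ge2$ with $2c^{-1}C^k\le\sqrt b$, and take $N=Cb$ and $T=b^{2n}$. Then $\vol B(o,Cb^{n+1})\le b^{k+1/2}\vol B(o,Cb^n)$ for all large $n$. Therefore
\begin{equation}\label{growth}
|B(o,r)|\le\vol B(o,r)=O(r^{k+1/2}).
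\end{equation}

\smallskip
\emph{Step 3: conclusion.} Every vertex of $V_z$ has a neighbor in each $V_{z\pm e_j}$. So if one of the sets $V_z$ is infinite, all of them are. Suppose that this is the case. For each $z\in\Z^k$ choose $o_z$ with $F(o_z)=z$ and $d(o,o_z)\le|z|_1$. Given an integer $r$, join $o_z$ to a point of $V_z\setminus B(o_z,r)$ by Lemma \ref{connected}. This produces at least $r$ vertices of $B(o_z,r)$ at which $|F-z|_\infty\le C_k$. Each vertex is obtained for at most $(2C_k+1)^k$ values of $z$. Summing over $|z|_\infty\le r$ gives
\[
|B(o,(k+1)r)|\ge(2C_k+1)^{-k}\,r^{k+1},
\]
which contradicts \eqref{growth}.
\end{proof}

For $k=0$ the proposition says that $G$ is finite. So our infinite graphs have $k\ge1$.

\section{Dimension and scaling limits}

We can now prove the results stated in the introduction.

\subsection{Unweighted graphs}

\begin{proof}[Proof of Theorem \ref{main}]
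We use the frame of Section \ref{s:coord}. The bound on $k$ and the first inequality in \eqref{dist} are contained in \eqref{lower}.

\smallskip
\emph{The distance.} By Proposition \ref{fibers},
\[
D(y):=\max\{d(y,z):\|F(z)-F(y)\|\le k\}
\]
is finite. By Carath\'eodory's theorem, applied in a facet of $K$, we can write
\[
F(y)-F(x)=\sum_{i=1}^kt_iv_i,\qquad t_i\ge0,\qquad\sum_{i=1}^k t_i=\|F(y)-F(x)\|,
\]
with vertices $v_i$ of $K$. Starting at $x$, follow $\lfloor t_i\rfloor$ edges with increment $v_i$, for $i=1,\dots,k$. We arrive at some $z$ with $\|F(z)-F(y)\|\le k$. Hence $d(x,y)\le\|F(x)-F(y)\|+D(y)$, and \eqref{dist} follows by symmetry. Applying \eqref{dist} to both terms in $d(y,z)\le d(y,x)+d(x,z)$, we also get
\begin{equation}\label{DL}
D(y)\le2D(x)+2\|F(x)-F(y)\|+k .
\end{equation}

\emph{The lattice.} The set $F(V)$ is invariant under translation by each vertex of $K$, and in particular by $\Z^k$. By Proposition \ref{fibers}, it is a finite union of cosets of $\Z^k$. It follows that the vertices of $K$ are rational. Let $\ell:\R\to\R$ be a $\Q$-linear map with kernel $\Q$. The transition probabilities are rational, so $\ell\circ F_j$ is harmonic for each coordinate $F_j$. It takes finitely many values, so it is constant, and equal to $0$. Thus $F(V)\subset N^{-1}\Z^k$ for some integer $N$. The map and the unit ball in the theorem are $NF$ and $NK$. For the rest of the proof we keep $F$ and $K$.

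\smallskip
\emph{Mass transport for the frame.} The following argument is in the spirit of \cite{BC}. Let $\nu_{G,o}$ be the conditional law of $F$ given $(G,o)$. We regard it as a measure on maps modulo constants, invariant under the automorphisms that fix $o$. Stationarity of the frame and reversibility of $\PP$ give, for measurable $\theta\ge0$,
\[
\EE\int\theta(G,o,F)\,d\nu_{G,o}=\EE\int\theta(G,X_1,F)\,d\nu_{G,o}=\EE\int\theta(G,o,F)\,d\nu_{G,X_1}.
\]
So $x\mapsto\nu_{G,x}$ is harmonic. By Lemma \ref{disp} it is constant. Integrating out $F$, we see that the frame, biased by $1/d_o$, is unimodular. We denote this law again by $\PP_0$.

\smallskip
\emph{The volume.} Let $n(x):=|F^{-1}(F(x))|$, and consider the random field
\[
Y_z:=\Big(|V_z|,\ \vol V_z,\ \max_{V_z}D\Big),\qquad z\in\Z^k .
\]
Moving the root to a vertex $y$ with $F(y)=e\in\Z^k$ replaces $Y$ by $Y_{e+\,\cdot}$. Fix $e$ and a measurable $\theta\ge0$. Let each $x$ send to each $y$ with $F(y)=F(x)+e$ the mass $\theta(Y^y)/(n(x)n(y))$, where $Y^y$ is the field seen from $y$. The mass transport principle reads
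\[
\EE_0\big[\theta(Y_{e+\,\cdot})/n(o)\big]=\EE_0\big[\theta(Y)/n(o)\big].
\]
So $Y$ is $\Z^k$-stationary under $\PP_0$ biased by $1/n(o)$. Next let $x$ send $d_y/n(x)$ to each $y$ with $F(y)-F(x)\in[0,1)^k$. The number $|F(V)/\Z^k|$ is constant by ergodicity, and we get
\[
\EE_0\big[\vol V_0/n(o)\big]=|F(V)/\Z^k|\cdot\EE_0d_o<\infty .
\]

We use the pointwise ergodic theorem for $\Z^k$ \cite{Kr} in the following form. If $(Z_z)$ is a stationary, nonnegative and integrable field, then $r^{-k}\sum_zZ_z\delta_{z/r}$ converges vaguely, almost surely, to Lebesgue measure times the conditional mean of $Z_0$ given the invariant events. With $Z_z=|V_z|\ge1$ we obtain
\begin{equation}\label{leb}
r^{-k}\sum_{x\in V}\delta_{F(x)/r}\longrightarrow c\cdot\mathrm{Leb},\qquad1\le c<\infty .
\end{equation}
With $Z_z=\vol V_z$ we obtain $\vol B(o,r)=O(r^k)$. Finally let $Z_z$ be the indicator of $\max_{V_z}D\le H$. Almost surely the limiting density is positive for some integer $H$. Then every point of $rK$ is within $o(r)$ of some $F(x)$ with $D(x)\le H$. By \eqref{DL}, $\max_{B(o,r)}D=o(r)$. This proves (i).

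By \eqref{dist},
\[
F^{-1}\big((r-D(o))K\big)\subset B(o,r)\subset F^{-1}(rK),
\]
so $|B(o,r)|/r^k\to c\,\mathrm{Leb}(K)$. For fixed $R$, the map $F/r$ from $(B(o,Rr),d/r)$ to $RK$ changes distances by $o(1)$ and has $o(1)$-dense image. Together with \eqref{leb}, this proves (ii).

\smallskip
\emph{The random walk.} The invariance principle was shown before \eqref{clt}; the laziness only changes the covariance by a factor. If $k\le2$, then $\vol B(o,r)=O(r^2)$, and $G$ is recurrent by the Nash-Williams criterion \cite{LP}. If $k\ge3$, take a self-avoiding path in $\Z^k$ from $0$ which stays within bounded distance of a ray with uniformly random direction. The probabilities with which it uses the edges of $\Z^k$ are square summable. Lift it to a path in $G$ from $o$, along edges with increments $\pm e_j$. The probability of each lattice edge is split among the edges above it, so the sum of squares does not increase. This gives a unit flow to infinity of finite energy, and $G$ is transient \cite{LP}.
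\end{proof}

\begin{proof}[Proof of Corollary \ref{finite}]
Let $\mathcal A_R$ be the event that the root has the stated property. It increases with $R$ and depends only on a ball of finite radius. If the corollary fails for some $\varepsilon$, there are $n_R\to\infty$ such that $\mathcal A_R$ has probability less than $1-\varepsilon$ in $G_{n_R}$ with a uniform root. Uniform integrability of the degrees implies tightness of these rooted graphs \cite{BLS}. A subsequential limit is unimodular and has finite mean degree. It has nonnegative curvature, since \eqref{nn} is a local condition. Under the limit, every $\mathcal A_R$ has probability at most $1-\varepsilon$. But by Theorem \ref{main}, their union has probability $1$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{repetitive}]
We may assume that $G$ is infinite. Repetitivity implies bounded degree, so the closure $\mathcal X$ of $\{(G,x):x\in V\}$ is compact. It also implies that $G$ belongs to every nonempty closed invariant subset of $\mathcal X$, where invariance refers to moving the root. All graphs in $\mathcal X$ have nonnegative curvature and bounded degree, hence polynomial growth \cite{BCH1,DLZ}. In particular they contain F{\o}lner sequences. Taking uniform roots in these sets and passing to a limit, we see that every nonempty compact invariant set of marked graphs over $\mathcal X$ carries a unimodular law, and hence an ergodic one.

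Let $k$ be the largest rank of a frame over any degree-biased ergodic unimodular law on $\mathcal X$. Take an ergodic frame of this rank, normalized as in Section \ref{s:coord}. Its support is compact and invariant. Let $\mathcal Y$ be a minimal nonempty closed invariant subset of the support. Harmonicity and \eqref{K} are closed conditions, so Section \ref{s:transport} applies to every element of $\mathcal Y$. An ergodic unimodular law on $\mathcal Y$, biased by the degree, is again a frame of maximal rank. By Proposition \ref{fibers}, there is $R$ for which the relatively open set
\[
\mathcal U:=\{(G',x,F)\in\mathcal Y:\ |F(y)-F(x)|_\infty>C_k\text{ whenever }d(x,y)=R\}
\]
is nonempty.

Let $(G',x,F)\in\mathcal U$. By Lemma \ref{connected}, every $y$ with $|F(y)-F(x)|_\infty\le1$ lies in $B(x,R)$. Every $z$ with $\|F(z)-F(x)\|\le k$ is within distance $k^2$ of such a $y$. So $D(x)\le R+k^2$. By minimality and compactness there is $R'$ such that every element of $\mathcal Y$ can be brought into $\mathcal U$ by moving the root at most $R'$ steps. By \eqref{DL}, $D$ is uniformly bounded on $\mathcal Y$. The projection of $\mathcal Y$ to $\mathcal X$ is closed and invariant, so it contains $G$. Thus $G$ has a map $F$ which satisfies \eqref{dist} with bounded $D$, and whose image contains $\Z^k$.
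\end{proof}

\begin{Ex}\label{ex}
Let $K\subset\R^k$ be a symmetric lattice polytope with nonempty interior. For a large integer $N$, the set $(NK\cap\Z^k)\setminus\{0\}$ generates $\Z^k$. Its Cayley graph has $\kappa\ge0$, since translation by $y-x$ moves $m_x$ to $m_y$ at cost $1$. The scaling limit is the normed space with unit ball $NK$. So Theorem \ref{main} gives the exact list of scaling limits, up to isometry.
\end{Ex}

\begin{Rmk}
Unimodularity cannot be dropped: the one-sided infinite path has $\kappa=0$, and its scaling limit is a half-line. We do not know whether $D$ can always be taken bounded in Theorem \ref{main}, as it can in Corollary \ref{repetitive}.
\end{Rmk}

\subsection{Weighted graphs}\label{s:weighted}

Let the edges carry symmetric weights $w_{xy}\ge1$, and allow loops with weights $w_{xx}\ge0$. Put $d_x=\sum_yw_{xy}$ and $m_x(y)=w_{xy}/d_x$, and keep the combinatorial distance. By adding loops to make $d_x$ constant, this setting also covers the non-normalized Laplacian on graphs of bounded degree.

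\begin{Thm}
Theorem \ref{main} holds for unimodular weighted graphs which satisfy \eqref{nn} and $\EE_0d_o<\infty$, with $2k$ at most the number of neighbors of any vertex. The only other change is that $F$ takes values in $\R^k$, and its image is a finite union of cosets of a lattice.
\end{Thm}

\begin{proof}
Regard the weights as part of the rooted graph. The proof of Theorem \ref{main} used that $p(x,x)\ge\frac34$, that $p(x,y)>0$ exactly when $x\simeq y$, and that $d_xp(x,y)$ is symmetric. These facts remain true. The bound $w_{xy}\ge1$ gives the first inequality in \eqref{growth} and the finiteness of the energy in the proof of transience. Rationality of $p$ was used only to show that $F(V)\subset\Q^k$.
\end{proof}

\end{document}
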